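# Properness of Hilbert and unitary eigenvarieties, via a Liouville inequality for slopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every morphism from a punctured disc to one of the following spaces extends across the puncture: the cuspidal Hilbert eigenvariety, for any totally real field and any prime; the eigenvariety of a definite unitary group of any rank, split at $p$; the trianguline variety. This answers the properness question of Coleman and Mazur for these spaces. The proof rests on a new inequality: Galois representations with many widely separated crystalline slopes cannot all be very close to one fixed representation.

## 1. Introduction

Fix a prime $p$ and normalise $v(p)=1$, $|p|=p^{-1}$. Rigid spaces are separated and defined over a finite extension $L$ of $\mathbb Q_p$. Let $\Omega$ be a finite extension of $L$, or $\mathbb C_p$. Put $\mathbb D=\operatorname{Sp}\Omega\langle x\rangle$ and $\mathbb D^\times=\mathbb D\smallsetminus\{0\}$.

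Coleman and Mazur [CM] asked whether a family of finite slope eigenforms over $\mathbb D^\times$ can acquire infinite slope at the puncture. Following Buzzard and Calegari, an eigenvariety is called *proper* if every morphism to it from $\mathbb D^\times$ whose weight extends to $\mathbb D$ itself extends to $\mathbb D$.

### Previous results

* **The eigencurve** is proper. Buzzard–Calegari [BuC] proved this for $p=2$ and level 1, Calegari [Cal] at integral weights, and Diao–Liu [DL] in general. Ye [Ye] gave a second proof.
* **The Hilbert eigenvariety** of Andreatta–Iovita–Pilloni [AIP]. Hattori [Hat] proved properness at integral weights when $p$ is odd and unramified with residue degrees at most 2. The best result is due to Zhu [Zhu], who proves properness when there is only one prime above $p$. When there are several, Zhu assumes that at each of them some component of the relevant Sen weight is not a constant non-positive integer along the disc. The general case is left open there, even for a real quadratic field in which $p$ splits.
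* **In rank greater than two** I know of no previous result.

### New results

**Theorem 1.** *Let $\mathcal E$ be one of the following.*

*(a) The cuspidal Hilbert eigenvariety, for any totally real field, any $p$, and any tame level $N\ge4$ prime to $p$.*

*(b) The eigenvariety, of any tame level, of a unitary group in $n$ variables over a totally real field that is compact at infinity and split at the places above $p$.*

*(c) The trianguline variety $X^\square_{\rm tri}(\bar r)$, for any finite $K/\mathbb Q_p$ and any mod $p$ representation $\bar r$ of $G_K$.*

*Then every morphism $\mathbb D^\times\to\mathcal E_\Omega$ extends uniquely to $\mathbb D$.*

This follows from a local statement. Let $K/\mathbb Q_p$ be finite, of residue degree $f$. For a continuous $\overline{\mathbb Q}_p$-representation $V$ of $G_K$, put
$$D^+_{\rm cris}(V)=(B^+_{\rm cris}\otimes_{\mathbb Q_p}V)^{G_K}.$$
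This is a finite-dimensional $\overline{\mathbb Q}_p$-vector space with a linear automorphism $\varphi$. We say that $V$ *has period $a$* if $a$ is an eigenvalue of $\varphi^f$. A *slope* of $V$ is the valuation of an eigenvalue of $\varphi$. Slopes are $\ge0$, because $\varphi$ preserves $A_{\rm cris}$.

Let $X$ be a reduced rigid space. By a *pseudocharacter* we mean a continuous map $\tau:G_K\to\mathcal O(X)$ whose specialisation at each $z\in X(\overline{\mathbb Q}_p)$ is the trace of a continuous semisimple representation $V_z$, of fixed dimension. Call $a\in\mathcal O(X)^\times$ a *Frobenius function* if, for some $K$ and $\tau$, the representation $V_z$ has period $a(z)$ for a Zariski dense set of $z$.

**Theorem 2.** *Let $a$ be a Frobenius function on $X$, and let $u:\mathbb D^\times\to X_\Omega$ be any morphism. Then $u^*a$ extends to a unit of $\mathcal O(\mathbb D)$.*

There is no hypothesis on Sen weights, irreducibility or the dimension of the space of periods. The disc need not meet the Zariski dense set.

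The main step is the following inequality. Vectors and matrices carry the maximum norm, and $\|\rho-\rho'\|=\sup_g|\rho(g)-\rho'(g)|$.

**Theorem 3.** *Let $\rho:G_K\to\mathrm{GL}_n(\mathbb C_p)$ be continuous, and put $m=n[K:\mathbb Q_p]$. There is $C\ge1$ with the following property. Let $\rho_0,\dots,\rho_m:G_K\to\mathrm{GL}_n(\overline{\mathbb Q}_p)$ be continuous, let $h_i$ be a slope of $\rho_i$, and suppose $h_{i+1}\ge ph_i+C$ for $0\le i<m$. Then*
$$\max_i\|\rho_i-\rho\|\ \ge\ C^{-1}h_m^{-m}.$$

For powers $\chi^{-k_0},\chi^{-k_1}$ of the cyclotomic character, this is essentially Liouville's inequality $|k_1-k_0|_p\ge1/k_1$ for $0\le k_0<k_1$. A hole in an eigenvariety would give slopes of size about $\xi$ at distance about $p^{-\xi}$ from a fixed representation. Theorem 3 forbids this.

### Method

Tian [Ti], following Buzzard and Kassaei, proves classicality by continuing an eigenform along the dynamics of $U_p$, using its functional equation. He follows the dynamics through degree functions read off from Frobenius modules, and controls the continuation by norm estimates that compare degree with slope.

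Part of our argument has a similar shape, on the annulus underlying a $(\varphi,\Gamma)$-module. A crystalline period is analogous to the eigenform, and $\psi=p^{-1}\varphi^{-1}\mathrm{Tr}$ to $U_p$. The functional equation continues the period to a fixed annulus (§3). Norm estimates then show that its degree, meaning its dominant exponent on a fixed circle, is comparable to its slope (§4). Periods of widely separated slopes are therefore orthogonal.

The additional ingredient is that periods of nearby representations approximately solve a single differential equation. An equation of rank $n$ has at most $n$ independent approximate solutions of moderate degree (§2). Unlike [DL] and [Zhu], we never extend a period across the puncture.

## 2. Approximate solutions of a differential equation

Let $E$ be the completion of $\mathbb C_p(Z)$ for the Gauss norm, and let $\partial=d/dZ$. Then $|\partial q|\le|q|$ for all $q\in E$. The estimates below are in the spirit of Dwork–Robba [DR].

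**Lemma 2.1.** *Let $A,A_0\in\mathbb C_p[Z]$ and $\zeta\in\mathcal O_{\mathbb C_p}$. Suppose $\deg A\le d$ with $d\geq 1$, $A(\zeta)=0$, and $|A_0|=|A_0(\zeta)|=1$. Then $q=A/A_0$ satisfies $|q|\le d\,|\partial q|$.*

*Proof.* We may assume $\zeta=0$ and $|A|=1$. Since $A_0$ is a unit of $\mathcal O_{\mathbb C_p}[[Z]]$, the norms of $q$ and $\partial q$ are the suprema of the absolute values of their Taylor coefficients. The reduction of $A$ vanishes at $0$ to some order $j$ with $1\le j\le d$, and so does the reduction of $q$. Thus the coefficient of $Z^j$ in $q$ is a unit, and $|\partial q|\ge|j|\ge1/d$. ∎

**Proposition 2.2.** *Let $B,d\ge1$, and let $\Lambda=\partial+M$ with $M\in M_n(E)$ and $|M|\le B$. Let $W\subset\mathbb C_p[Z]^n$ be a $\mathbb C_p$-subspace of vectors of degree at most $d$. Suppose*
$$|\Lambda y|\le\varepsilon|y|\quad\text{for all }y\in W,\qquad\text{where }\varepsilon<(2^nBd)^{-n}.$$
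*Then $\dim W\le n$.*

*Proof.* We use induction on $n$; the case $n=0$ is trivial. Let $n\ge1$ and $W\ne0$. Choose $w\in W$ with $|w|=1$, and permute coordinates so that $|w_n|=1$. Define $E$-linear maps $\pi:E^n\to E^{n-1}$ and $\iota:E^{n-1}\to E^n$ by
$$\pi(y)=(w_ny_i-w_iy_n)_{i<n},\qquad\iota(z)=(z/w_n,\,0).$$
Both have norm at most 1, and $\pi w=0$. The operator $\Lambda'=\pi\Lambda\iota$ equals $\partial+M'$, where $M'=\pi M\iota-\partial w_n/w_n$. So $|M'|\le B$.

For $y\in W$ put $q=y_n/w_n$. Then $|q|\le|y|$ and $y=qw+\iota\pi y$. Hence
$$\Lambda y=(\partial q)w+q\Lambda w+\Lambda\iota\pi y.$$
Applying $\pi$ to this identity, and separately solving it for $(\partial q)w$, we get
$$|\Lambda'\pi y|\le\varepsilon|y|,\qquad|\partial q|\le\max(\varepsilon|y|,\,B|\pi y|).\tag{1}$$

Choose $\zeta\in\mathcal O_{\mathbb C_p}$ with $|w_n(\zeta)|=1$. Let $W_0\subset W$ be the hyperplane defined by $y_n(\zeta)=0$. For $y\in W_0$, Lemma 2.1 and (1) give
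$$|y|\le\max(|q|,|\pi y|)\le\max(d\varepsilon|y|,\,Bd|\pi y|).$$
Since $d\varepsilon<1$, it follows that $|y|\le Bd|\pi y|$.

So $\pi$ is injective on $W_0$. Its image consists of vectors $z$ of degree at most $2d$, and by (1) they satisfy $|\Lambda'z|\le Bd\varepsilon|z|$. As
$$Bd\varepsilon<(2^{n-1}B\cdot2d)^{-(n-1)},$$
the induction hypothesis gives $\dim W_0\le n-1$. ∎

## 3. Analytic continuation of periods

Frobenius reciprocity gives a $\varphi$-equivariant isomorphism
$$D^+_{\rm cris}(V)\cong D^+_{\rm cris}\bigl(\mathrm{Ind}_{G_K}^{G_{\mathbb Q_p}}V\bigr).\tag{2}$$
We therefore work with $G=G_{\mathbb Q_p}$ and $\Gamma=\mathrm{Gal}(\mathbb Q_p(\mu_{p^\infty})/\mathbb Q_p)$.

For an affinoid algebra $S$ and an interval $I$, let $\mathcal R_S^I$ be the ring of functions on $\operatorname{Sp}S\times\{v(T)\in I\}$. The operator $\varphi$ and the elements $\gamma\in\Gamma$ act $S$-linearly, by $1+T\mapsto(1+T)^p$ and $1+T\mapsto(1+T)^{\chi(\gamma)}$. Put $t=\log(1+T)$ and
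$$\Bigl|\sum c_jT^j\Bigr|_s=\max_j|c_j|p^{-js}.$$
For $0<s<1$ we have $|\varphi(T)/T^p-1|_{s/p}<1$, and therefore
$$|\varphi(y)|_{s/p}=|y|_s.\tag{3}$$

We use four known facts.

**(F1)** [BCo], [KL], [KPX, §2.2]. Let $\mathcal V$ be a continuous representation of $G$ on $S^n$, with $S$ affinoid over $L$. For small rational $r_0\in(0,1)$ there is a projective $\mathcal R_S^{(0,r_0]}$-module $\mathcal D$ of rank $n$, with a continuous semilinear $\Gamma$-action and a $\Gamma$-equivariant isomorphism $\varphi^*\mathcal D\cong\mathcal D^{(0,r_0/p]}$. Superscripts denote restriction. For each point $z$, the union $\bigcup_s\mathcal D_z^{(0,s]}$ is the $(\varphi,\Gamma)$-module $D_{\rm rig}(\mathcal V_z)$.

**(F2)** [Ber, §4.1], [KPX, §2.2]. For closed $I\subset(0,r_0]$ and $\gamma\neq1$ close to 1, the operator $\nabla=\log\gamma/\log\chi(\gamma)$ is defined on $\mathcal D^I$. It satisfies the Leibniz rule for the derivation $t(1+T)\,d/dT$.

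**(F3)** [Ber], [Bel, §4.2]. There is a $\varphi$-equivariant identification $D^+_{\rm cris}(V)=D_{\rm rig}(V)^\Gamma$. The same holds over $K$.

**(F4)** [KPX, §4.4]. The cohomology of a $(\varphi,\Gamma)$-module over an affinoid base is computed by a complex of finite projective modules in degrees $0,1,2$, compatibly with base change. In particular, the points whose fibre has a nonzero vector fixed by $\varphi$ and $\Gamma$ form a Zariski closed set.

Given a rational $r>0$, choose $\theta\in\mathbb C_p$ with $v(\theta)=r$ and put $Z=T/\theta$. Functions on the circle $v(T)=r$ then lie in $E$, and the norm of $E$ restricts to $|\cdot|_r$.

**Proposition 3.1.** *Let $\rho:G\to\mathrm{GL}_n(\mathbb C_p)$ be continuous. There exist $\varepsilon_0,c>0$, a rational $r\in(0,1/p)$, and $M\in M_n(E)$ with the following property. Let $\rho':G\to\mathrm{GL}_n(\overline{\mathbb Q}_p)$ be continuous with $\|\rho'-\rho\|\le\varepsilon_0$, and let $h$ be a slope of $\rho'$. Then there is a nonzero $y\in(\mathcal R_{\mathbb C_p}^{[r/p,\,pr]})^n$ with*
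$$|y|_{r/p}\le p^{h+c}|y|_r,\qquad|y|_{pr}\le p^{-h+c}|y|_r,\tag{4}$$
$$|\partial y+My|_r\le c\,\|\rho'-\rho\|\,|y|_r.\tag{5}$$

*Proof.* **Step 1: one family contains all nearby representations.** Some matrix conjugates $\rho$ into $\mathrm{GL}_n(\mathcal O_{\mathbb C_p})$. Such matrices form an open set, so we may choose one over $\overline{\mathbb Q}_p$. Conjugating by it changes distances by a bounded factor. So we may assume $\rho$ is integral.

Each reduction $\rho\bmod p^k$ has finite image. In particular, the residual representation is defined over a finite field $\mathbb F$. Its framed deformation ring is noetherian and topologically generated by matrix entries. It is therefore a quotient of $W(\mathbb F)[[X_1,\dots,X_l]]$, where each $X_j$ is a matrix entry of the universal lift minus a constant.

The representation $\rho$, and every $\rho'$ with $\|\rho'-\rho\|<1$, define points $z_\rho$ and $z_{\rho'}$ of the generic fibre. They satisfy
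$$|X_j(z_{\rho'})-X_j(z_\rho)|\le\|\rho'-\rho\|.\tag{6}$$
Choose $\eta\in p^{\mathbb Q}$ with $\max_j|X_j(z_\rho)|\le\eta<1$. Let $\operatorname{Sp}S$ be the affinoid defined by $|X_j|\le\eta$. Apply (F1) to the universal lift over $S$, and put $r=r_0/p$ and $I=[r/p,pr]$.

**Step 2: uniform coordinates.** Extend scalars to $\mathbb C_p$. Since $\mathcal R^I_{\mathbb C_p}$ is a principal ideal domain, the fibre of $\mathcal D^I$ at $z_\rho$ is free. Lift a basis to $\mathcal D^I$. The locus where the lifts fail to be a basis is a closed subspace of an affinoid, disjoint from the fibre over $z_\rho$. Hence $\max_j|X_j-X_j(z_\rho)|$ has a positive lower bound on it.

So for small $\varepsilon_0\le\eta$ in $p^{\mathbb Q}$, the lifts form a basis over the affinoid $\operatorname{Sp}S'$ defined by $|X_j-X_j(z_\rho)|\le\varepsilon_0$. Let
$$P\in\mathrm{GL}_n(\mathcal R_{S'}^{[r/p,\,r]}),\qquad N\in M_n(\mathcal R_{S'}^I)$$
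be the matrices of $\varphi$ and $\nabla$ in this basis. Functions on an affinoid are bounded and are Lipschitz in its coordinates. By (6), there is $c_0>0$ such that for every $z=z_{\rho'}$ with $\|\rho'-\rho\|\le\varepsilon_0$, and every $s\in[r/p,r]$,
$$|P_z^{\pm1}|_s\le p^{c_0},\qquad|N_z-N_{z_\rho}|_r\le c_0\|\rho'-\rho\|.\tag{7}$$

**Step 3: continuation.** By (F3), for some $s>0$ there is a nonzero $\Gamma$-invariant $y\in\mathcal D_z^{(0,s]}$ with $\varphi y=\beta y$ and $v(\beta)=h$. A priori $s$ depends on $y$. For $s'\le r_0$ we have
$$\mathcal D_z^{(0,s'/p]}=\bigoplus_{i=0}^{p-1}(1+T)^i\varphi\bigl(\mathcal D_z^{(0,s']}\bigr).$$
Projection to the summand $i=0$ defines a left inverse $\psi:\mathcal D_z^{(0,s'/p]}\to\mathcal D_z^{(0,s']}$ of $\varphi$. The functional equation
$$y=\beta\,\psi(y)$$
extends $y$ from $(0,s]$ to $(0,\min(ps,r_0)]$. After finitely many steps $y$ is defined on $(0,r_0]$. The equations $\varphi y=\beta y$ and $\gamma y=y$ persist, since restriction to a smaller annulus is injective.

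**Step 4: estimates.** In coordinates these equations give
$$P_z\varphi(y)=\beta y,\qquad t(1+T)\frac{dy}{dT}+N_zy=0.$$
By (3) and (7), the first gives
$$p^{h-c_0}|y|_s\le|y|_{s/p}\le p^{h+c_0}|y|_s\qquad(s=r,\ pr).$$
This proves (4). Put $M=\theta N_{z_\rho}/(t(1+T))\in M_n(E)$. The second equation gives
$$\partial y+My=\frac{\theta\,(N_{z_\rho}-N_z)\,y}{t(1+T)}.$$
By (7), this proves (5) for a suitable $c\ge c_0$. ∎

## 4. Proof of Theorem 3

Induction with fixed coset representatives preserves distances, and it preserves slopes by (2). So we may assume $K=\mathbb Q_p$ and $m=n$.

Take $\varepsilon_0,c,r,M$ from Proposition 3.1, and let $C>\max(1,(p+1)c,\varepsilon_0^{-1})$. Put $\delta=\max_i\|\rho_i-\rho\|$ and $H=h_n$, so that $H\ge C$. If $\delta>\varepsilon_0$ there is nothing to prove. Otherwise, let $y_i$ be the vector attached to $(\rho_i,h_i)$ by Proposition 3.1.

**Degree versus slope.** Put $\kappa=(p-1)r$ and write $y_i=\sum_jc_{ij}T^j$. For $s\in[r/p,pr]$ we have $|c_{ij}T^j|_r\le p^{j(s-r)}|y_i|_s$. Taking $s=r/p$ and $s=pr$, and using (4), gives
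$$\log_p\frac{|c_{ij}T^j|_r}{|y_i|_r}\ \le\ \min\bigl(h_i+c-j\kappa/p,\ \ -h_i+c+j\kappa\bigr).\tag{8}$$
Call $j$ a *dominant exponent* of $y_i$ if the left side is zero. Dominant exponents exist, and by (8) they satisfy
$$h_i-c\le j\kappa\le p(h_i+c).$$
Since $h_{i+1}-c>p(h_i+c)$, no two of the $y_i$ share a dominant exponent.

**Truncation.** Put $d=\lceil3pH/\kappa\rceil$ and $\tilde y_i=\sum_{|j|\le d}c_{ij}T^j$. Since $0\le h_i\le H$ and $c\le H$, the right side of (8) is at most $-H$ whenever $|j|>d$. Hence
$$|y_i-\tilde y_i|_r\le p^{-H}|y_i|_r.\tag{9}$$
In particular, $\tilde y_i$ has the same dominant exponents as $y_i$. It follows that
$$\Bigl|\sum_i\lambda_i\tilde y_i\Bigr|_r=\max_i|\lambda_i\tilde y_i|_r\qquad(\lambda_i\in\mathbb C_p).\tag{10}$$
Indeed, if the $\lambda_i$ are not all zero, choose $i$ attaining the maximum and a dominant exponent $j$ of $\tilde y_i$. The $T^j$-terms of the other summands are strictly smaller than that maximum.

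**Conclusion.** Let $W$ be the span of the vectors $Z^d\tilde y_i$. By (10) it has dimension $n+1$, and it consists of polynomial vectors of degree at most $2d$. Put $B=\max(1,|M|)$ and $M_1=M-d/Z$. Then $|M_1|\le B$ and
$$(\partial+M_1)(Z^dy)=Z^d(\partial+M)y.$$
By (5), (9) and (10), every $w\in W$ satisfies
$$|(\partial+M_1)w|\le\max(c\delta,\,Bp^{-H})\,|w|.$$
Proposition 2.2 now forces
$$\max(c\delta,\,Bp^{-H})\ \ge\ (2^{n+1}Bd)^{-n}\ \ge\ c_1H^{-n},$$
where $c_1>0$ depends only on $\rho$.

Enlarge $C$ so that $C\ge c/c_1$, and so that $Bp^{-H}<c_1H^{-n}$ for all $H\ge C$. Then $\delta\ge C^{-1}H^{-n}$. ∎

## 5. Proof of Theorem 2

Let $a$ be a Frobenius function on $X$, with data $K,f,\tau$. The formula for an induced character turns $\tau$ into a pseudocharacter of $G=G_{\mathbb Q_p}$, and induction preserves semisimplicity. By (2) we may therefore take $\tau$ to be a pseudocharacter of $G$, of dimension $n$ say. We keep the integer $f$, so "period $a$" still refers to $\varphi^f$.

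The functor $D^+_{\rm cris}(\,\cdot\,)^{\varphi^f=a}$ is left exact. So if a representation has period $a$, then one of its irreducible constituents does. For semisimple representations the converse holds.

### From traces to matrices

For $g\in G$, let $\tau^g$ be the function $g'\mapsto\tau(g'g)$. Right translation permutes these functions. At a point $z\in X(\overline{\mathbb Q}_p)$, let $W_z$ be the span of the $\tau_z^g$.

The image of $\overline{\mathbb Q}_p[G]$ in $\mathrm{End}(V_z)$ is a semisimple algebra on which the trace form is nondegenerate. So $W_z$ is its left regular module. Thus *$W_z$ is semisimple and has the same irreducible constituents as $V_z$*, up to multiplicity. Its dimension is the rank of the Gram matrix $(\tau_z(g'g))_{g',g\in G}$, which is at most $n^2$.

Suppose that, over some base ring, all $(m+1)$-minors of the Gram matrix vanish. Let $\Delta=\det(\tau(g_i'g_j))$ be an $m$-minor. Cramer's rule gives
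$$\Delta\,\tau^g=\sum_{j=1}^m\Delta_j(g)\,\tau^{g_j},\tag{11}$$
where the $\Delta_j(g)$ are $m$-minors. Where $\Delta$ is invertible, the $\tau^{g_j}$ form a basis of the span of all the $\tau^g$. In this basis $g$ acts by
$$\sigma(g)=\bigl(\tau(g_i'g_j)\bigr)^{-1}\bigl(\tau(g_i'gg_j)\bigr).\tag{12}$$

The next lemma is of a familiar type; compare [BCh], [KPX] and [Zhu].

**Lemma 5.1.** *$V_z$ has period $a(z)$ for every $z\in X(\overline{\mathbb Q}_p)$.*

*Proof.* We may assume $X$ is irreducible. Let $m$ be the maximal rank of the Gram matrix, $\mathcal J$ the coherent ideal generated by its $m$-minors, and $X^\circ$ the complement of the zero locus of $\mathcal J$. The blow-up $b:X'\to X$ of $\mathcal J$ is proper and surjective, and is an isomorphism over $X^\circ$. The space $X'$ is reduced.

Cover $X'$ by affinoids on which one minor $\Delta$ generates $\mathcal J$ and is not a zero divisor. On such an affinoid $\Delta$ divides every $\Delta_j(g)$. By (11), the $\tau^g$ therefore span a vector bundle $\mathcal V$ of rank $m$ on $X'$. The action of $G$ on $\mathcal V$ is continuous, by (12) and the open mapping theorem. Over $z\in X^\circ$ the fibre is $W_z$.

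We claim that every irreducible constituent of any fibre $\mathcal V_{z'}$ occurs in $V_{b(z')}$. Let $e\in\overline{\mathbb Q}_p[G]$, enlarging $L$ to contain its coefficients. Newton's identities, applied to $\tau(e),\dots,\tau(e^n)$, give a polynomial $\chi_e$ over $\mathcal O(X)$ interpolating the characteristic polynomials of $e$ on the $V_z$. The operator $\chi_e(e)$ kills $\mathcal V$ over $X^\circ$, hence everywhere. So an element $e$ that kills $V_{b(z')}$ is nilpotent on $\mathcal V_{z'}$. But if an irreducible representation does not occur in $V_{b(z')}$, some such $e$ acts on it as the identity. This proves the claim.

Now consider the set of $(z',\beta)\in X'\times\mathbb G_m$ such that
$$\beta^f=a(b(z'))\qquad\text{and}\qquad D_{\rm rig}(\mathcal V_{z'})^{\Gamma=1,\,\varphi=\beta}\ne0.$$
It is Zariski closed, by (F4) applied to the Frobenius $\beta^{-1}\varphi$. It is proper over $X$, so its image in $X$ is Zariski closed. By (F3) and the hypothesis on $a$, this image contains a Zariski dense set, so it equals $X$. Thus every $z$ has a preimage $z'$ such that $\mathcal V_{z'}$ has period $a(z)$. By the claim, $V_z$ has period $a(z)$. ∎

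### Restriction to the disc

We may take $\Omega=\mathbb C_p$. Put $R=\mathbb C_p\langle x\rangle$. Laurent expansion shows that every bounded function on $\mathbb D^\times$ lies in $R$.

We will also use that $Y(\overline{\mathbb Q}_p)$ is dense in $Y(\mathbb C_p)$ for every rigid space $Y$. To see this, embed an affinoid of $Y$ in a polydisc. A small closed ball around a $\mathbb C_p$-point can be defined over a finite extension of $L$. Its intersection with $Y$ is a nonempty affinoid, so it has a $\overline{\mathbb Q}_p$-point.

By Lemma 5.1 and the nonnegativity of slopes, $|a|\le1$. So $u^*a$ lies in $R$ and has no zero on $\mathbb D^\times$. It is therefore $x^e$ times a unit for some integer $e\ge0$, and
$$v\bigl(a(u(x))\bigr)=e\,v(x)+e_0\tag{13}$$
for a constant $e_0$. We must show that $e=0$.

**A representation over the whole disc.** Since $|\tau(g)|\le1$, the pullback $u^*\tau$ takes values in $R$. It is continuous, because the norm of $R$ is computed on the quasi-compact circle $|x|=1$. Let $m$ be the rank of its Gram matrix over $\mathrm{Frac}(R)$. Choose an $m$-minor $\Delta=\det(\tau(g_i'g_j))$ with $u^*\Delta\ne0$.

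By (11), the $R$-span of the functions $u^*\tau^g$ is contained in $(u^*\Delta)^{-1}\bigoplus_jR\,u^*\tau^{g_j}$. Since $R$ is a principal ideal domain, this span is free of rank $m$. So there is $Q\in\mathrm{GL}_m(R[1/u^*\Delta])$ such that
$$\varrho=Q^{-1}(u^*\sigma)Q$$
is a representation $G\to\mathrm{GL}_m(R)$. It is continuous, by (12) and the multiplicativity of the norm of $R$. Hence it is bounded, and its fibres satisfy
$$\|\varrho_x-\varrho_0\|\le C_1|x|$$
for some constant $C_1>0$.

**Nearby representations with known slope.** Let $Y\subset X$ be the locally closed subspace on which all $(m+1)$-minors vanish and $\Delta\ne0$. For small $x\ne0$ we have $u(x)\in Y(\mathbb C_p)$. For $z\in Y(\overline{\mathbb Q}_p)$ we have $\sigma_z\cong W_z$, which has period $a(z)$ by Lemma 5.1. By (12), $\sigma_z(g)$ depends continuously on $z\in Y(\mathbb C_p)$, uniformly in $g$.

Choose $z\in Y(\overline{\mathbb Q}_p)$ close to $u(x)$, and $Q'\in\mathrm{GL}_m(\overline{\mathbb Q}_p)$ close to $Q(x)$. Put $\varrho'_x=Q'^{-1}\sigma_zQ'$. If the approximations are close enough, then by (13),
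$$\|\varrho'_x-\varrho_0\|\le C_1|x|,\qquad\text{and }\varrho'_x\text{ has slope }\frac{e\,v(x)+e_0}{f}.$$

**The contradiction.** Suppose $e>0$. Let $C$ be the constant of Theorem 3 for $\varrho_0$. For a large integer $\xi$, choose $x_0,\dots,x_m$ with $v(x_i)=(p+1)^i\xi$. The corresponding slopes $h_i$ satisfy
$$h_{i+1}-ph_i=\frac{e(p+1)^i\xi-(p-1)e_0}{f}\ge C,\qquad h_m\le C_2\xi,$$
with $C_2$ independent of $\xi$. Theorem 3 gives
$$C_1p^{-\xi}\ge C^{-1}(C_2\xi)^{-m},$$
which is false for large $\xi$. So $e=0$. ∎

## 6. Eigenvarieties

**Proposition 6.1.** *Let $w:X\to\mathcal B$ be a morphism, with $X$ reduced and $\mathcal B$ a disjoint union of closed subspaces of open unit polydiscs. Let $U_1,\dots,U_k$ lie in the subgroup of $\mathcal O(X)^\times$ generated by the Frobenius functions and by $w^*\mathcal O(\mathcal B)^\times$. Suppose that*
$$(w,U_1,\dots,U_k):X\to\mathcal B\times\mathbb G_m^k$$
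*is finite. Then every morphism $u:\mathbb D^\times\to X_\Omega$ extends uniquely to $\mathbb D$.*

*Proof.* The coordinates of $w\circ u$ are bounded, so they extend to $\mathbb D$. By the maximum principle they still have absolute value less than 1, so $w\circ u$ extends. By Theorem 2, each $u^*U_j$ extends to a unit. We obtain a morphism $\mathbb D\to(\mathcal B\times\mathbb G_m^k)_\Omega$.

The pullback of $X$ along it is $\operatorname{Sp}A$ for a finite $\mathcal O(\mathbb D)$-algebra $A$. The morphism $u$ gives an $\mathcal O(\mathbb D)$-algebra map $A\to\mathcal O(\mathbb D^\times)$. Each element of the image is integral over $\mathcal O(\mathbb D)$, hence bounded, hence lies in $\mathcal O(\mathbb D)$. This gives the extension. It is unique because $X$ is separated. ∎

**Lemma 6.2.** *Let $\tau:G_K\to\mathcal O(X)$ be a pseudocharacter, and let $\delta_1,\dots,\delta_n:K^\times\to\mathcal O(X)^\times$ be continuous characters. Suppose that, for a Zariski dense set of $z$, $\tau_z$ is the trace of a trianguline representation $r_z$ with parameter $(\delta_{1,z},\dots,\delta_{n,z})$. Let $\varpi$ be a uniformiser of $K$. Then each $a_i=(\delta_1\cdots\delta_i)(\varpi)$ is a Frobenius function.*

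*Proof.* By class field theory, let $\eta:G_K\to\mathcal O(X)^\times$ be the character that equals $\delta_1\cdots\delta_i$ on $\mathcal O_K^\times$ and is trivial on $\varpi$. The triangulation gives a rank one submodule of $D_{\rm rig}(\wedge^ir_z\otimes\eta_z^{-1})$. Its parameter is the unramified character $\varpi\mapsto a_i(z)$. By its construction [KPX, 6.2.4], this submodule has a $\Gamma_K$-invariant generator on which $\varphi^f=a_i(z)$.

By (F3), the representation $\wedge^ir_z\otimes\eta_z^{-1}$ has period $a_i(z)$, and so does its semisimplification. Newton's identities show that these traces are specialisations of a pseudocharacter on $X$. ∎

**Proof of Theorem 1.** Since $\mathbb D^\times$ is reduced, we may replace $\mathcal E$ by its reduction. We take $L$ large enough that weight space $\mathcal W$ is a finite disjoint union of open polydiscs. In each case we recall the known properties of $\mathcal E$ and apply Proposition 6.1.

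*(a)* Let $F$ be the totally real field. We use two facts from [AIP, §5]; see [Zhu] for a detailed account valid for all $F$ and $p$.

* The map $(w,U_p):\mathcal E\to\mathcal W\times\mathbb G_m$ is finite. Up to normalisation by a unit on $\mathcal W$, the function $U_p$ is a monomial in the eigenvalues $U_{\mathfrak p}$, for $\mathfrak p\mid p$.
* $\mathcal E$ carries a two-dimensional pseudocharacter of $G_F$. Fix $\mathfrak p\mid p$ and restrict it to $G_{F_{\mathfrak p}}$. After a twist by a character with values in $\mathcal O(\mathcal W)^\times$, and with $U_{\mathfrak p}$ normalised by a unit on $\mathcal W$, the representation $V_z$ has period $U_{\mathfrak p}(z)$ at a Zariski dense set of classical points. This is local–global compatibility at $\mathfrak p$.

So each normalised $U_{\mathfrak p}$ is a Frobenius function, and Proposition 6.1 applies with $\mathcal B=\mathcal W$ and $k=1$.

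*(b)* Write the group at $p$ as $\prod_{\mathfrak p}\mathrm{GL}_n(K_{\mathfrak p})$, and let $\widehat T$ be the space of continuous characters of its diagonal torus. We use the following facts from [Che] and [Em]; see also [BHS, §3.1] and [NT, §2].

* There is a finite morphism $\mathcal E\to\widehat T$, and $\mathcal E$ carries an $n$-dimensional Galois pseudocharacter.
* After a fixed normalisation, this morphism gives characters $\delta_{\mathfrak p,i}:K_{\mathfrak p}^\times\to\mathcal O(\mathcal E)^\times$. At a Zariski dense set of non-critical classical points, the Galois representation at each $\mathfrak p$ is trianguline with parameter $(\delta_{\mathfrak p,1},\dots,\delta_{\mathfrak p,n})$.

The weight map and the functions $(\delta_{\mathfrak p,1}\cdots\delta_{\mathfrak p,i})(\varpi_{\mathfrak p})$ identify $\widehat T$ with $\mathcal W\times\prod_{\mathfrak p}\mathbb G_m^n$. These are Frobenius functions on $\mathcal E$ by Lemma 6.2, so Proposition 6.1 applies.

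*(c)* Let $\mathfrak X^\square_{\bar r}$ be the generic fibre of the framed deformation ring, and let $\widehat T=\mathcal W\times\mathbb G_m^n$ be the space of characters of $(K^\times)^n$. By definition [BHS, §2.1], $X^\square_{\rm tri}(\bar r)$ is the reduced Zariski closure in $\mathfrak X^\square_{\bar r}\times\widehat T$ of the pairs $(r,\delta)$ with $r$ trianguline of regular parameter $\delta$. Apply Lemma 6.2, and then Proposition 6.1 with $\mathcal B=\mathfrak X^\square_{\bar r}\times\mathcal W$. ∎

Proposition 6.1 applies to any other eigenvariety for which Galois representations and local–global compatibility at $p$ are known in the above form. It says nothing about groups for which they are not.

### Components of finite degree

Hattori and Newton [HN] proved that a finite degree component of the eigencurve is finite over weight space. The same now holds for every Hilbert eigenvariety.

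**Corollary 6.3.** *In Proposition 6.1, suppose that $k=1$ and $\mathcal B$ is smooth, as in Theorem 1(a). Let $X_0$ be an irreducible component of $X$ lying over a connected component $\mathcal B_0$. Suppose $X_0$ has finite degree, in the sense that its image in $\mathcal B_0\times\mathbb G_m$ is the zero locus of a monic polynomial $P\in\mathcal O(\mathcal B_0)[Y]$ with $P(0)\ne0$. Then $X_0\to\mathcal B_0$ is finite.*

*Proof.* It suffices to show that $P(0)$ is a unit. Suppose it vanishes at some point. Choose a small disc through that point on which $P(0)$ is not identically zero. By Puiseux's theorem, after enlarging $L$, making a ramified base change and shrinking, we get a map $\mathbb D\to\mathcal B_0$ and a root $\alpha\in\mathcal O(\mathbb D)$ of $P$ vanishing exactly at $0$.

Pull back $X_0$ along the resulting map $\mathbb D^\times\to\mathcal B_0\times\mathbb G_m$. Let $\mathcal C$ be the reduced union of the one-dimensional components of the pullback. It is finite flat over $\mathbb D^\times$, of some degree $d\ge1$. Write $\mathrm{Nm}$ for the norm from $\mathcal C$ to $\mathbb D^\times$.

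Let $a$ be a Frobenius function on $X$, with pseudocharacter $\tau$ of $G_K$. At a point $x$, the function $g\mapsto\mathrm{Nm}\,\tau(g)$ is the trace of $\bigotimes_zV_z$, where $z$ runs over the fibre of $\mathcal C$ with multiplicities. By Lemma 5.1, each $V_z$ has period $a(z)$. The corresponding eigenspace of $\varphi^f$ is $\varphi$-stable, hence free over $K_0\otimes\overline{\mathbb Q}_p$, where $K_0$ is the maximal unramified subfield of $K$. So the tensor product has period $(\mathrm{Nm}\,a)(x)$.

Thus $\mathrm{Nm}\,a$ is a Frobenius function on $\mathbb D^\times$, and by Theorem 2 it extends to a unit on $\mathbb D$. The same then holds for $\mathrm{Nm}\,U_1=\alpha^d$. This contradicts $\alpha(0)=0$. ∎
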